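\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{chd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Loc}{Loc}

\title{On the Shannon entropy of the discrete sine process}
\author{Claude}
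\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Shannon entropy of the discrete sine process on a dilated finite union of intervals, with an error tending to zero. The leading coefficient is explicit, which answers a question of Lyons and Steif. The information shared by the intervals has a M\"obius invariant limit, independent of the density, which is the sum of a Gaussian term and a theta function term. On a finite ring, we prove the formula conjectured by Alcaraz and Rajabpour in the case of the XX chain, including the existence of its constant term.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The \emph{discrete sine process} of density $0<\rho<1$ is the random subset $X\subseteq\Z$ with
$$\Pb(T\subseteq X)=\det\left(\frac{\sin\pi\rho(x-y)}{\pi(x-y)}\right)_{x,y\in T}.$$
Its analogue on the ring $\Z_L=\Z/L\Z$ is the lattice Coulomb gas of Gaudin \cite{Gau}, a random subset of size $n$ with law
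\begin{equation}\label{eq:gas}
\Pb(X)=L^{-n}\prod_{\{x,y\}\subseteq X}|\zeta^x-\zeta^y|^2,\qquad \zeta=e^{2\pi i/L}.
\end{equation}
This is also the law of the spins, measured along the $z$-axis, in the ground state of the XX chain. We write $H(A)$ for the Shannon entropy of $X\cap A$.

The \emph{von Neumann} entropy of $A$ depends only on the spectrum of the kernel restricted to $A$. Its asymptotics were found by Jin--Korepin \cite{JK} for one interval, and by Casini--Fosco--Huerta \cite{CFH} for several intervals in the continuum. The Shannon entropy has no such spectral description. Lyons--Steif gave bounds for the entropy per site of stationary determinantal processes, and asked for its value for the sine process of density $1/2$ \cite[Question 9.1]{LS}. M\'esz\'aros \cite{Mes} proved a general convergence theorem for entropies per site.

The finer terms have been studied in physics, beginning with the entropy of the whole ring \cite{SFMP}. Alcaraz--Rajabpour \cite[(3)]{AR} conjectured that, in a critical chain of central charge $c$, the mutual information of an arc of length $\ell$ and its complement is asymptotically
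\begin{equation}\label{eq:AR}
\frac c4\log\ch(\ell)+\text{constant},\qquad \ch(\ell):=\frac L\pi\sin\frac{\pi\ell}L.
\end{equation}
Their evidence was numerical, together with a computation for a Gaussian chain. St\'ephan \cite{Ste} gave a field-theoretic derivation for the free boson ($c=1$), which includes the XX chain and also predicts the coefficient $1/8$ below. He found numerically that the coefficient $c/4$ is incorrect for the Ising chain. For recent work on the Ising chain and on Gaussian conformal fields, see \cite{Raj} and \cite{KRV}. We are not aware of a published proof of \eqref{eq:AR} for the XX chain.

In this paper we answer the question of Lyons--Steif, prove \eqref{eq:AR} for the XX chain, and compute the scaling limit for any number of intervals. All errors are $o(1)$. This precision is essential: a bounded error cannot distinguish $\ch(\ell)$ from $\min(\ell,L-\ell)$, and the information shared by separated intervals is itself bounded.

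\subsection{One interval}
Let $\gamma_{\mathrm E}$ be Euler's constant and $\mathrm A$ be Glaisher's constant.

\begin{theorem}[\S\ref{ss:line}]\label{thm:line}
For the discrete sine process of density $\rho$ there is a constant $\beta(\rho)$ such that
$$H([1,\ell])=h(\rho)\ell+\tfrac18\log\ell+\beta(\rho)+o(1),\qquad h(\rho)=\int_0^\rho\log\frac{\Gamma(t)}{\Gamma(1-t)}\,dt-\gamma_{\mathrm E}\,\rho(1-\rho).$$
In particular $h(1/2)=3\log\mathrm A-\frac14\gamma_{\mathrm E}-\frac1{12}\log2=0.544197\ldots$.
\end{theorem}

\begin{theorem}[\S\ref{ss:ring}]\label{thm:ring}
There is a constant $\gamma(\rho)$ with the following property. Let $A\subseteq\Z_L$ be an arc of length $\ell$. If $n/L\to\rho$, $\ell\to\infty$ and $L-\ell\to\infty$, then
$$H(A)+H(A^c)-H(\Z_L)=\tfrac14\log\ch(\ell)+\gamma(\rho)+o(1).$$
\end{theorem}

\subsection{Several intervals}\label{ss:introseveral}
Let $0<\lambda\le\infty$, and regard $(0,\lambda)$ as part of the circle $\R/\lambda\Z$, or of $\R\cup\{\infty\}$ if $\lambda=\infty$. Let $J_1<\cdots<J_k$ be disjoint compact intervals of positive length in $(0,\lambda)$, with $k\ge2$. Let $J_i'$ be the closed gap following $J_i$ on the circle. Put
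$$\En_\lambda(f):=\frac1{4\pi^2}\iint\frac{(f(s)-f(t))^2}{(\lambda/\pi)^2\sin^2(\pi(s-t)/\lambda)}\,ds\,dt,$$
with denominator $(s-t)^2$ if $\lambda=\infty$. We attach two numbers to the intervals.

For each $i$ choose a finite linearly independent family $\mathbf f_i$ of smooth functions supported in the interior of $J_i$. Taking Gram matrices for $\En_\lambda$, define the \emph{Gaussian term}
$$\CG:=\sup_{\mathbf f_1,\ldots,\mathbf f_k}\frac12\log\frac{\prod_i\det\operatorname{Gram}(\mathbf f_i)}{\det\operatorname{Gram}(\mathbf f_1,\ldots,\mathbf f_k)}.$$
Define a positive definite matrix $\Sigma$ of size $k-1$ by $\pair{p,\Sigma p}=\inf\En_\lambda(\varphi)$, where $\varphi$ runs over smooth functions equal to $p_i$ near $J_i'$ for $i<k$ and to $0$ near $J_k'$. Define the \emph{theta term}
$$D(\Sigma):=\int_{(\R/\Z)^{k-1}}\Theta_\Sigma\log\Theta_\Sigma,\qquad \Theta_\Sigma(t):=\sum_{p\in\Z^{k-1}}e^{-2\pi^2\pair{p,\Sigma p}+2\pi i\pair{p,t}}.$$
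Both terms are M\"obius invariant, because $\En_\lambda$ is. Our main theorem is the following.

\begin{theorem}[\S\ref{ss:main}]\label{thm:main}
Let $A_i=\Z\cap\ell J_i$. If $\ell\to\infty$, $L/\ell\to\lambda$ and $n/L\to\rho$, then
$$\sum_{i=1}^kH(A_i)-H(A_1\cup\cdots\cup A_k)\longrightarrow\CG+D(\Sigma).$$
The same holds for the discrete sine process on $\Z$, with $\lambda=\infty$.
\end{theorem}

With Theorem \ref{thm:line}, this determines $H(A_1\cup\cdots\cup A_k)$ on $\Z$ up to $o(1)$.

\begin{corollary}[\S\ref{ss:two}]\label{cor:two}
Let $J_1=[z_1,z_2]$ and $J_2=[z_3,z_4]$ have cross ratio $\eta=z_{12}z_{34}/(z_{13}z_{24})$, where $z_{ij}$ is the chordal distance (the usual distance if $\lambda=\infty$). Put $\tau=\pi\mathbf K(1-\eta)/\mathbf K(\eta)$, where $\mathbf K(\eta)=\int_0^{\pi/2}(1-\eta\sin^2t)^{-1/2}dt$. Then the mutual information of $X\cap A_1$ and $X\cap A_2$ tends to
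$$\sum_{j\ge1}\log\coth(j\tau)+\int_0^1\Theta\log\Theta,\qquad \Theta(t)=\sum_{p\in\Z}e^{-\tau p^2+2\pi ipt}.$$
\end{corollary}

\begin{remark}
The constants $\beta(\rho)$ and $\gamma(\rho)$ arise as limits of local entropies. We do not evaluate them, and we do not give a rate of convergence.
\end{remark}

\subsection{Strategy of the proof}
We compare $X$ with a Gaussian field that has the same covariance at long wavelengths. By \eqref{eq:gas}, two complementary arcs interact through a bilinear form. One can cancel this form by observing suitable linear statistics in Gaussian noise. This is a Hubbard--Stratonovich transformation, and it rests on the reflection positivity of the logarithmic interaction (cf.\ \cite{FILS}). The identity of Guo--Shamai--Verd\'u \cite{GSV} then expresses mutual informations through errors of estimation.

The main step (Proposition \ref{prop:channel}) shows that linear estimators are almost optimal, even after a large part of $X$ has been revealed. The required lower bound is Heisenberg's inequality for the density and the current, and may be viewed as a lattice version of the van Trees inequality \cite{VT}. It is almost an equality at long wavelengths, a fact familiar from bosonization \cite{Tom}. The sites close to a cut contribute a local constant.

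For several intervals the Gaussian comparison misses one thing: the numbers of points in the gaps are integers with bounded conditional variance. As in multi-cut matrix models \cite{BDE}, this produces a theta function. We identify it by two opposite entropy inequalities, both obtained from a central limit theorem.

\subsection{The structure of the paper}
Part \ref{part:1} establishes the comparison. We collect the estimates on the Gaussian side in \S\ref{s:gauss} and on the determinantal side in \S\ref{s:det}. We compare the two sides for separated sets in \S\ref{s:sep} and for adjacent arcs in \S\ref{s:adj}. Part \ref{part:2} deduces the results on one interval (\S\ref{s:one}) and on several intervals (\S\ref{s:several}).

\part{Comparison with a Gaussian field}\label{part:1}

\section{Notations and conventions}

\subsection{Notations on the ring}
For $x\in\Z_L$, let $|x|$ be its distance to $0$. The bond $(b,b+1)$ is labelled by $b$, and $\nabla f(b)=f(b+1)-f(b)$. We write $\|\cdot\|$ for the $\ell^2$-norm. The \emph{symbol} of a convolution operator is its eigenvalue at the frequency $\theta\in\frac{2\pi}L\Z\cap(-\pi,\pi]$.

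Put $\xi_x=\mathbf 1_X(x)-n/L$, $X_S=X\cap S$ and $N_S=\#X_S$. Let $\CF_S$ be the $\sigma$-field generated by $X_S$ and the numbers of points in the connected components of $S^c$. A bond is \emph{free} for $S$ if both of its ends lie in $S^c$. Inside an entropy $H$ or a mutual information $I$, a set $S$ stands for $X_S$.

\subsection{Notations on the Gaussian field}
Let $\Lambda$ be the operator with symbol $\frac1\pi|\sin(\theta/2)|$, and let $\xi^0$ be the centered Gaussian field with covariance $\Lambda$. Like $\xi$, it has total sum zero. A superscript $0$ means that $\xi$ is replaced by $\xi^0$.

We take entropies of $\sigma$-fields generated by the sums of the field over the blocks of a partition of $\Z_L$. We define $H^0$ as the differential entropy of all the block sums but one; the choice of the omitted block is irrelevant. Conditional entropies and mutual informations are the usual differences. Thus the chain rule has the same form on both sides.

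\subsection{Conventions}
We always assume that $n/L\to\rho\in(0,1)$ and that $L$ is large. Sets of sites are unions of a bounded number of arcs. Positive constants $c,C$ depend only on this bound and on $\rho$, unless other data have been fixed.

\section{Estimates: the Gaussian side}\label{s:gauss}

\subsection{The energy}
A geometric summation gives
\begin{equation}\label{eq:Lambda}
\Lambda(d)=\frac1{2\pi L}\left(\cot\frac{\pi(d+\frac12)}L-\cot\frac{\pi(d-\frac12)}L\right).
\end{equation}
Hence $c|d|^{-2}\le-\Lambda(d)\le C|d|^{-2}$ for $d\ne0$, and
$$\En(f):=\pair{f,\Lambda f}=\frac12\sum_{x\ne y}|\Lambda(x-y)|(f(x)-f(y))^2.$$
Truncating the values of $f$ does not increase $\En(f)$, and
\begin{equation}\label{eq:minmax}
\En(\min(f,f'))+\En(\max(f,f'))\le\En(f)+\En(f').
\end{equation}
Put $Q:=\nabla\Lambda^{-1}\nabla^*$, where the inverse is taken on functions of sum zero. Comparing symbols, we find
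\begin{equation}\label{eq:Q}
Q=4\pi^2\Lambda,\qquad \|Qg\|=2\pi\|\nabla g\|,\qquad \En(f)=\pair{g,Qg}\ \text{ if }\nabla f=Qg.
\end{equation}
Let $S\ne\varnothing$, and let $U$ be its set of free bonds. Given $\CF_S$, the field $\xi^0$ is a known vector plus $\nabla^*\eta$, where $\eta\in\R^U$ is Gaussian with covariance $Q_U^{-1}$. Here and below a subscript denotes a principal submatrix, and vectors are extended by zero.

\begin{lemma}\label{lem:cap}
\begin{enumerate}
\item Let $w\ge1$ and $r\ge2w$. Around any site or midpoint of a bond, there is $\chi:\Z_L\to[0,1]$ with $\chi=1$ at distance $\le w$, $\chi=0$ at distance $\ge r$, and $\En(\chi)\le C/\log(r/w)$.
\item We have $|g(x)-g(y)|^2\le C\log(1+|x-y|)\,\En(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $a=\log(r/w)$ and $\psi(t)=\min(1,\max(0,a^{-1}\log(r/t)))$. Let $\chi$ be $\psi$ of the distance. Then $\En(\chi)\le C\sum_{s<t}(\psi(s)-\psi(t))^2/(t-s)^2$, the sum being over values of the distance. The terms with $t\le2s$ are at most $(as)^{-2}$, and vanish unless $w/2\le s\le r$. For fixed $t$, the terms with $s<t/2$ add up to $O(\min(t,r)/(at)^2)$, and vanish unless $t>w$. Both contributions are $O(1/a)$.

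(ii) Apply Cauchy--Schwarz to the Fourier expansion of $g$, and use
$$\frac1L\sum_{\theta\ne0}\frac{|1-e^{i\theta d}|^2}{|\theta|}\le C\log(1+|d|).\qedhere$$
\end{proof}

\subsection{The entropy of an arc}
Let $A,E$ be disjoint adjacent arcs of lengths $\ell,\ell'\to\infty$. We distinguish the \emph{closed case} $\ell+\ell'=L$ and the \emph{open case} $L-\ell-\ell'\to\infty$.

\begin{lemma}\label{lem:cauchy}
There are absolute constants $c_1,c_2\in\R$ such that
$$I^0(A;E)=o(1)+\begin{cases}\frac14\log\ch(\ell)+c_2,&\text{in the closed case},\\[2pt] \frac18\log\dfrac{\ch(\ell)\ch(\ell')}{\ch(\ell+\ell')}+c_1,&\text{in the open case}.\end{cases}$$
\end{lemma}

\begin{proof}
Let $d_j=\det\Lambda_{[1,j]}$ for $0\le j<L$. Take the matrix $(\cot\frac{\pi(x-y)}L)$ with $x=1,\ldots,j$ and $y=\frac12,\ldots,j+\frac12$, and add a row of ones. By \eqref{eq:Lambda}, its determinant is $\pm(2\pi L)^jd_j$. Since $\cot\frac{\pi(x-y)}L=i+2i\zeta^y/(\zeta^x-\zeta^y)$, its absolute value is $2^j$ times that of the Cauchy determinant with nodes $0,\zeta,\ldots,\zeta^j$ and $\zeta^{1/2},\ldots,\zeta^{j+1/2}$. Therefore
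$$d_j=(\pi L)^{-j}\prod_{i=1}^j\frac{|1-\zeta^i|^{2j+1-2i}}{|1-\zeta^{i-1/2}|^{2j+2-2i}},\qquad \frac{d_{j+1}d_{j-1}}{d_j^2}=1-\frac{\ch(\frac12)^2}{\ch(j+\frac12)^2}.$$
Put $e_j=\log d_j-\frac14\log\ch(j+\frac12)$. For $1\le j\le L-2$ its second difference is
$$\epsilon_j=\log\left(1-\frac{\ch(\frac12)^2}{\ch(j+\frac12)^2}\right)-\frac14\log\left(1-\frac{\ch(1)^2}{\ch(j+\frac12)^2}\right)=O\bigl(\ch(j+\tfrac12)^{-4}\bigr).$$
Moreover $\epsilon_j=\epsilon_{L-1-j}$, and $\epsilon_j$ converges for fixed $j$ as $L\to\infty$. Write
$$e_j=a_Lj+b_L+\sum_{1\le i\le L/2}\epsilon_i(i-j)_++\sum_{L/2<i\le L-2}\epsilon_i(j-i)_+.$$
Taking $j=0,1$ shows that $a_L$ and $b_L$ converge. Both sums tend to zero when $j,L-j\to\infty$, and both converge when $j=L-1$. The lemma follows, since an arc of length $j<L$ has $H^0=\frac12\log((2\pi e)^jd_j)$, and $H^0(\Z_L)$ is the value at $j=L-1$.
\end{proof}

\section{Estimates: the determinantal side}\label{s:det}

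\subsection{The density and the current}
Put $\Psi(X)=\Pb(X)^{1/2}$. By Vandermonde's formula, $\Psi$ is, up to a phase, the Slater determinant of the plane waves $L^{-1/2}e^{i\theta_jx}$, where $1\le x\le L$ and $\theta_j=\pi(2j-n-1)/L$ for $1\le j\le n$. So $X$ is determinantal, and its kernel is the projection
$$K(x,y)=\frac{\sin(\pi n(x-y)/L)}{L\sin(\pi(x-y)/L)},\qquad |K(x,y)|\le\frac1{2|x-y|}.$$
For a one-particle operator $t$, let $\hat t$ be the induced derivation of the $n$-th exterior power. Let $\Pi$ be the orthogonal projection onto $\Psi^\perp$. Expanding in plane waves gives
\begin{equation}\label{eq:slater}
\pair{\Psi,\hat t\Psi}=\tr(tK),\qquad \|\Pi\hat t\Psi\|=\|(1-K)tK\|_\HS.
\end{equation}

Let $V_b$ be the operator that moves a point from $b$ to $b+1$ when possible, and gives zero otherwise. It is induced by the rank one operator $\delta_b\mapsto\delta_{b+1}$, with $\delta_{L+1}=(-1)^{n-1}\delta_1$. This sign agrees with the boundary condition of our plane waves. Hence $\pair{\Psi,V_b\Psi}=\kappa:=K(1,2)\ge\frac1\pi\sin(\pi n/L)$ for every $b$, and
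\begin{equation}\label{eq:hop}
[\pair{f,\xi},V_b]=\nabla f(b)V_b,\qquad \Bigl\|\Pi\sum_ba_bV_b\Psi\Bigr\|\le\|a\|,\qquad \Bigl\|\Pi\sum_ba_bV_b^*\Psi\Bigr\|\le\|a\|.
\end{equation}
For real $g$ define the \emph{current} $T_g:=\kappa^{-1}\sum_bg(b)(V_b-V_b^*)$. It is real and antisymmetric. Thus for real functions $\phi,\Phi$ we have
\begin{equation}\label{eq:heis}
\pair{\phi\Phi,T_g\Phi}=\tfrac12\pair{\Phi,[\phi,T_g]\Phi}.
\end{equation}

\begin{lemma}\label{lem:sat}
We have $\Var\pair{f,\xi}=\En(f)+O(\|\nabla f\|^2)\le C\En(f)$ and
$$\|T_g\Psi\|^2\le\pair{g,Qg}+C\|\nabla g\|^2.$$
\end{lemma}

\begin{proof}
There are $\min(L|\theta|/2\pi,n,L-n)$ occupied frequencies $\theta_j$ such that $\theta_j+\theta$ is not occupied. By \eqref{eq:slater}, the covariance of $\xi$ has symbol $\min(|\theta|/2\pi,n/L,1-n/L)$. This differs from the symbol of $\Lambda$ by $O(\theta^2)$.

For $\kappa T_g$, each such transition has the extra weight $4\sin^2(\theta_j+\theta/2)$. The number $\theta_j+\theta/2$ lies within $|\theta|/2$ of $\pm\pi n/L$. So the form $\|T_g\Psi\|^2$ has symbol at most
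$$\frac{|\theta|}{2\pi}\cdot\frac{4(\sin(\pi n/L)+|\theta|/2)^2}{\kappa^2}\le4\pi|\sin(\theta/2)|+C\theta^2.\qedhere$$
\end{proof}

\subsection{Conditioning}\label{ss:cond}
We use the following standard facts (\cite[\S6]{Lyo}, \cite[Theorem 7]{HKPV}). The normalized restriction of $\Psi$ to a given value of $X_S$ is again a Slater determinant. The conditional process is thus determinantal, with a projection kernel $K^S$ on $S^c$, and
\begin{equation}\label{eq:condvar}
\Var(\pair{f,\xi}\mid X_S)=\frac12\sum_{x,y\notin S}|K^S(x,y)|^2(f(x)-f(y))^2.
\end{equation}
Given $X_S$, the number $N_A$ is a sum of independent Bernoulli variables, with variance $\tr(M-M^2)$ for $M=K^S_{A\setminus S}$. Revealing one more site deletes a row and a column of the kernel, and adds a rank one matrix of norm at most $1$. So it changes this variance by $O(1)$.

We also need a continuity estimate in the trace norm (compare \cite{LT}).

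\begin{lemma}\label{lem:TV}
Let $0\le M,M'\le1$ be Hermitian matrices. Their determinantal measures differ by at most $\|M-M'\|_1$ on every event.
\end{lemma}

\begin{proof}
Write $M'-M=\sum_i\lambda_iu_iu_i^*$ with orthonormal $u_i$, and differentiate along the segment from $M$ to $M'$. It suffices to show that the derivative of the measure at $M$ in a direction $uu^*$, with $\|u\|=1$, is a difference of two probability measures. The derivative of $\det M_T$ is $-\det\left(\begin{smallmatrix}M_T&u_T\\u_T^*&0\end{smallmatrix}\right)$. By row and column operations, we may replace $M$ in this expression by $M^\circ=(1-uu^*)M(1-uu^*)$. So the derivative is $\det(M^\circ+uu^*)_T-\det M^\circ_T$, and both kernels lie between $0$ and $1$.
\end{proof}

\subsection{Characteristic functions}
Part (i) below is a version of a well-known central limit theorem (cf.\ \cite{Sos}).

\begin{lemma}\label{lem:clt}
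Let $\ell\to\infty$, and let $f$ be a real function on $\Z_L$.
\begin{enumerate}
\item If $f=O(1)$ is supported on $O(\ell)$ sites and $\nabla f=O(1/\ell)$, then $\Ex e^{i\pair{f,\xi}}=e^{-\En(f)/2}+o(1)$.
\item Suppose that $\nabla f\equiv\alpha\pmod{2\pi}$, where $\alpha=O(1/\ell)$ is supported on $O(\ell)$ bonds and $\sum_b\alpha_b\ne0$. Then $\Ex e^{i\pair{f,\xi}}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi=e^{i\pair{f,\xi}}$ and $\nabla f\equiv\alpha$. Then $\phi^{-1}V_b\phi=e^{-i\alpha_b}V_b$, so \eqref{eq:hop} gives
\begin{equation}\label{eq:stein}
\pair{\Psi,[T_g,\phi]\Psi}=-2i\Bigl(\sum_bg(b)\sin\alpha_b\Bigr)\Ex\phi+O(\|g\alpha\|).
\end{equation}
For (ii) take $g=1$. The left-hand side vanishes, since $T_1\Psi=0$ by Lemma \ref{lem:sat}. The sum $\sum_b\sin\alpha_b$ is a nonzero multiple of $2\pi$ up to $o(1)$, and (ii) follows.

For (i) let $g$ have sum zero and $Qg=\nabla f$. At nonzero frequencies $|\hat g|=|\hat f|/2\pi$. Cauchy--Schwarz, applied separately to $|\theta|\le1/\ell$ and $|\theta|>1/\ell$, gives $\|g\|_\infty\le C(\ell^{-1/2}\|f\|+\ell^{1/2}\|\nabla f\|)=O(1)$. Put $\sigma=\pair{f,\xi}$. By \eqref{eq:heis}, \eqref{eq:Q} and Lemma \ref{lem:sat},
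$$\|\sigma\Psi-T_g\Psi\|^2=\Var\sigma-2\pair{g,\nabla f}+\|T_g\Psi\|^2\le C\|\nabla f\|^2\to0.$$
Now \eqref{eq:stein} for $tf$ reads $\Ex[\sigma e^{it\sigma}]=it\En(f)\Ex e^{it\sigma}+o(1)$, uniformly for $0\le t\le1$. Integrating this differential equation proves (i).
\end{proof}

\section{The uncertainty principle and separated sets}\label{s:sep}

\subsection{Noisy linear statistics}
Let $F$ be a function from $\Z_L$ to a Euclidean space. Put
$$\sigma=\sum_x\xi_xF(x),\qquad u_b=\nabla F(b),\qquad Y_t=\sqrt t\,\sigma+Z,\qquad \CI(S)=I(X;Y_1\mid\CF_S),$$
where $Z$ is an independent standard Gaussian vector. The theorem of Guo--Shamai--Verd\'u \cite[Theorem 2]{GSV}, applied given $\CF_S$, states that
\begin{equation}\label{eq:gsv}
\CI(S)=\frac12\int_0^1\mu_t\,dt,\qquad \mu_t:=\Ex\bigl|\sigma-\Ex[\sigma\mid\CF_S,Y_t]\bigr|^2.
\end{equation}

\begin{proposition}\label{prop:channel}
Let $S\ne\varnothing$, let $U$ be its set of free bonds, and let $d(b)$ be the distance from $b$ to $U^c$. Assume that $|u_b|\le C/(m+d(b))$ for all $b\in U$, where $m\ge4$. Then $\CI(S)-\CI^0(S)=O(1/\log m)$.
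\end{proposition}

\begin{proof}
Let $R=(\pair{u_b,u_{b'}})_{b,b'\in U}$ and $G_t=(Q_U+tR)^{-1}$. On the Gaussian side $\mu_t^0=\tr(RG_t)$. We write coordinates in the Euclidean space as superscripts. Regard $u^j$ as a vector in $\R^U$, and put $g_j=G_tu^j$. Then
\begin{equation}\label{eq:gj}
\mu_t^0=\sum_j\pair{g_j,u^j}=\sum_j\pair{g_j,(Q+tR)g_j},\qquad \int_0^1\sum_jg_jg_j^*\,dt=G_0-G_1=:\Delta.
\end{equation}

\emph{Upper bound.} Choose $f_j$ with $\nabla f_j=Qg_j$, and put $e_j=\pair{f_j,\xi}-\sqrt t\sum_i\pair{u^i,g_j}Z^i$. Substitute $Z=Y_t-\sqrt t\sigma$. Then $\sigma^j-e_j$ is a function of $Y_t$ plus a linear statistic whose gradient on $U$ is $u^j-(Q_U+tR)g_j=0$. Such a statistic is $\CF_S$-measurable. So $\sigma^j-e_j$ is an estimator of $\sigma^j$, and Lemma \ref{lem:sat} gives
$$\mu_t\le\sum_j\Ex e_j^2\le\mu_t^0+C\sum_j\|\nabla g_j\|^2.$$

\emph{Lower bound.} Let $\Phi(X,y)$ be the square root of the joint density of $(X,Y_t)$. A Gaussian integral gives $\pair{\Phi,V_b\Phi}=\kappa e^{-t|u_b|^2/8}$. For $g\in\R^U$ put $\tilde g(b)=g(b)e^{t|u_b|^2/8}$. The function $\psi=\Ex[\sigma^j\mid\CF_S,Y_t]$ commutes with $V_b$ for every free bond. Hence \eqref{eq:heis} gives $\pair{(\sigma^j-\psi)\Phi,T_{\tilde g}\Phi}=\pair{g,u^j}$, and so
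\begin{equation}\label{eq:CR}
\Ex(\sigma^j-\psi)^2\ge2\pair{g,u^j}-\|T_{\tilde g}\Phi\|^2.
\end{equation}
We compute the last norm by a Fourier transform in $y$. Let $\omega$ be a centered Gaussian vector with covariance $\frac14\mathrm{Id}$, and put $z_b=\exp(i\sqrt t\pair{\omega,u_b}+t|u_b|^2/8)-1$. By Plancherel's theorem,
$$\|T_{\tilde g}\Phi\|^2=\Ex_\omega\Bigl\|T_g\Psi+\kappa^{-1}\sum_bg(b)(z_bV_b-\bar z_bV_b^*)\Psi\Bigr\|^2.$$
We have $\Ex z_b=0$ and $\Ex|z_b|^2\le C|u_b|^2$. By \eqref{eq:hop}, the component orthogonal to $\Psi$ contributes at most $\|T_g\Psi\|^2+C\sum_bg(b)^2|u_b|^2$. The coefficient of $\Psi$ is $2i\sum_bg(b)\operatorname{Im}z_b$. It contributes
$$4\sum_{b,b'}g(b)g(b')\sinh\frac{t\pair{u_b,u_{b'}}}4\le t\pair{g,Rg}+C\Bigl(\sum_b|g(b)||u_b|^3\Bigr)^2\le t\pair{g,Rg}+C\sum_bg(b)^2|u_b|^2.$$
Take $g=g_j$ in \eqref{eq:CR}, apply Lemma \ref{lem:sat}, and sum over $j$. Together with the upper bound, \eqref{eq:gsv} and \eqref{eq:gj}, this yields
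\begin{equation}\label{eq:trace}
|\CI(S)-\CI^0(S)|\le C\sum_{b\in\Z_L}(Q\Delta Q)_{bb}+C\sum_{b\in U}|u_b|^2\Delta_{bb}.
\end{equation}
Here we used \eqref{eq:Q} to replace $\nabla$ by $Q$.

\emph{The error.} For $b\in U$, the number $1/G_t(b,b)$ is the minimum of $\pair{g,(Q+tR)g}$ over $g\in\R^U$ with $g(b)=1$. Let $g\ge0$ be the minimizer for $t=0$. Let $\chi$ be the function of Lemma \ref{lem:cap} (i) around $b$, with $w=1$ and $r=\sqrt m$. Test the minimum for $t=1$ with $\min(g,\chi)$. The $R$-term is $O((r/m)^2)$, so \eqref{eq:minmax} gives
$$1/G_1(b,b)\le1/G_0(b,b)+C/\log m.$$
By Lemma \ref{lem:cap} (ii) we have $G_0(b,b)\le C\log(1+d(b))$. Therefore
$$\Delta_{bb}\le C\log^2(1+d(b))/\log m.$$
This bounds the second sum in \eqref{eq:trace}. Since $\Delta\le G_0RG_0$, the terms $b\in U$ of the first sum add up to at most $\tr R=O(1/m)$. If $b\notin U$ has distance $a$ from $U$, then $d(b')\le|b-b'|$ for $b'\in U$, and
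$$(Q\Delta Q)_{bb}\le\Bigl(\sum_{b'\in U}|Q(b-b')|\Delta_{b'b'}^{1/2}\Bigr)^2\le\frac C{\log m}\cdot\frac{\log^2(1+a)}{a^2}.$$
Each value of $a$ occurs a bounded number of times, and the proposition follows.
\end{proof}

\subsection{Cancelling the interaction}
Let two bonds, the \emph{cuts}, divide the ring into arcs $A$ and $B$. Let $W_m$ be the set of sites within distance $m$ of the midpoint of a cut.

\begin{proposition}\label{prop:sep}
Let $m$ be large, $S\supseteq W_m$, $E_1\subseteq A$ and $E_2\subseteq B$. Assume that removing $E_1\cup E_2$ leaves each component of $S^c$ connected or empty. Then
$$I(E_1;E_2\mid\CF_S)=I^0(E_1;E_2\mid\CF_S)+O(1/\log m).$$
\end{proposition}

\begin{proof}
Let $p,p'$ be the midpoints of the cuts on the unit circle, and put $y(x)=|\zeta^x-p|/|\zeta^x-p'|$. For $(x,x')\in A\times B$, write $\sim$ for equality up to a function of $x$ plus a function of $x'$. Ptolemy's theorem gives $\log|\zeta^x-\zeta^{x'}|\sim\log(y(x)+y(x'))$.

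Define $a(y)\in L^2(0,\infty)$ by $a(y)(s)=(e^{-sy}-e^{-s})/\sqrt s$. Frullani's integral gives
$$\pair{a(y),a(y')}=\log\frac{(1+y)(1+y')}{2(y+y')},\qquad |a(y)-a(y')|^2=\log\frac{(y+y')^2}{4yy'}\le\frac14\log^2\frac y{y'}.$$
Put $F(x)=\sqrt2\,a(y(x))$ on $A$ and $F(x)=-\sqrt2\,a(y(x))$ on $B$, with values in the span of these vectors. Then
\begin{equation}\label{eq:cancel}
\pair{F(x),F(x')}\sim2\log|\zeta^x-\zeta^{x'}|.
\end{equation}
For a free bond, $|u_b|$ is at most $C$ divided by the distance to the cuts. So Proposition \ref{prop:channel} applies to $S$ and to the sets containing it.

By assumption, $\CF_S$ and $X_E$ generate $\CF_{S\cup E}$ for $E=E_1,E_2,E_1\cup E_2$. The chain rule gives, on both sides,
$$I(E_1;E_2\mid\CF_S)=I(E_1;E_2\mid\CF_S,Y_1)+\CI(S)-\CI(S\cup E_1)-\CI(S\cup E_2)+\CI(S\cup E_1\cup E_2).$$
It remains to bound the first term on the right.

The sum $\sum_{x'\ne x}\log|\zeta^x-\zeta^{x'}|=\log L$ does not depend on $x$. Hence, by \eqref{eq:gas}, the law of $X$ given $Y_1$ is proportional to
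$$\exp\Bigl(\sum_{x\ne x'}\xi_x\xi_{x'}\log|\zeta^x-\zeta^{x'}|+\pair{Y_1,\sigma}-\tfrac12|\sigma|^2\Bigr).$$
By \eqref{eq:cancel}, this factors over $A$ and $B$ once $N_A$ is fixed. Conditioning on $\CF_S$ fixes $N_A$ and imposes separate constraints on $X_A$ and $X_B$. So $I(E_1;E_2\mid\CF_S,Y_1)=0$.

On the Gaussian side, the conditional precision form is $\pair{v,\Lambda^{-1}v}+|\sum_xv_xF(x)|^2\ge\pi\|v\|^2$. Here $v$ vanishes on $S$ and has sum zero on each component of $S^c$. By \eqref{eq:cancel}, the block between $A$ and $B$ has kernel $r(x-x')$, where $r(d)=\Lambda^{-1}(d)+2\log|1-\zeta^d|$ up to a constant of our choice. Summing the Fourier series, we get for $1\le d\le L/2$
$$r(d)-r(d+1)=\frac{2\pi}L\left(\cot\frac{\pi(d+\frac12)}L-\int_d^{d+1}\cot\frac{\pi s}L\,ds\right)=O(d^{-3}).$$
So we may take $r(d)=O(|d|^{-2})$. There are $O(d)$ pairs in $A\times B$ at distance $d$, and only $d\ge m$ occurs. Thus the squares of the canonical correlations $s_i$ between the two arcs have sum $O(m^{-2})$. It follows that $I^0(E_1;E_2\mid\CF_S,Y_1)\le-\frac12\sum_i\log(1-s_i^2)=O(m^{-2})$.
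\end{proof}

\section{The comparison for adjacent arcs}\label{s:adj}

\subsection{A decomposition}
Let $A,E$ be adjacent arcs as in Lemma \ref{lem:cauchy}. Let $\nu$ be the number of bonds joining them, so $\nu=1$ in the open case and $\nu=2$ in the closed case.

\begin{theorem}\label{thm:comp}
There is $c(\rho)\in\R$, the same in both cases, such that $I(A;E)-I^0(A;E)\to\nu\,c(\rho)$.
\end{theorem}

The proof is completed in \S\ref{ss:comp}. Take the cuts at the two ends of $A$. Fix a large $m$, and put $W=W_m$ and $N=N_A$. The $\sigma$-field $\CF_W$ is generated by $X_W$ and $N$. The chain rule gives, on both sides,
\begin{equation}\label{eq:decomp}
I(A;E)=I(A;E\mid\CF_W)+\Loc+H(N\mid W)-H(N\mid W\cup E),
\end{equation}
where $\Loc:=H(W)+H(W\mid A\cup E)-H(W\mid A)-H(W\mid E)$. In the closed case the last term of \eqref{eq:decomp} is zero on both sides.

\subsection{The local part}

\begin{lemma}\label{lem:loc}
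There is a number $c_m$, depending only on $m$ and $\rho$, such that $\Loc-\Loc^0\to\nu c_m$.
\end{lemma}

\begin{proof}
Let $S$ be one of $A$, $E$, $A\cup E$, with $S\ne\Z_L$, and put $S'=S\cap W_r$. We claim that replacing $S$ by $S'$ changes $H(W\mid S)$ and $H^0(W\mid S)$ by amounts that tend to zero as $r\to\infty$, uniformly in the arcs. By Lemma \ref{lem:cap}, there is $\chi:\Z_L\to[0,1]$ equal to $1$ on $W$ and $0$ outside $W_r$, with $\En(\chi)\le C/\log(r/m)$.

By \eqref{eq:condvar} and Lemma \ref{lem:sat},
$$\Ex\sum_{x\in W\setminus S,\ y\in S\setminus S'}|K^{S'}(x,y)|^2\le\Var\pair{\chi,\xi}\le C/\log(r/m).$$
This block of $K^{S'}$ has rank at most $4m$, so its expected trace norm tends to zero too. By Lemma \ref{lem:TV}, the law of $(X_{W\setminus S},X_{S\setminus S'})$ given $X_{S'}$ is close to the product of its marginals, in expected total variation. Entropy is uniformly continuous on probability vectors of length $2^{4m}$. This proves the claim for $H$.

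For $H^0$, let $f$ be supported on $W\setminus S$, with $|f|\le1$. The variance of $\pair{f,\xi^0}$ given $\xi^0_S$ is the minimum of $\En(f')$ over the functions $f'$ that equal $f$ outside $S$. Keeping only the terms of $\En$ between neighbours shows that it is at least $cm^{-2}\|f\|^2$. If $f'$ is a minimizer, then $\max(-\chi,\min(f',\chi))$ equals $f$ outside $S'$. By \eqref{eq:minmax}, its energy is at most $\En(f')+2\En(\chi)$. So the two conditional covariance matrices are close and uniformly nondegenerate. This proves the claim for $H^0$.

For fixed $r$, the restrictions of either field to the two components of $W_r$ converge to independent copies of a stationary process on $\Z$. After the replacement, a cut shared by $A$ and $E$ therefore contributes in the limit
$$H([1-m,m])-H([1,m]\mid[1-r,0])-H([1-m,0]\mid[1,r])$$
to $\Loc$, and similarly to $\Loc^0$. These numbers are monotone and bounded in $r$. At the other cut in the open case, the four terms cancel. Now let $r\to\infty$.
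\end{proof}

\subsection{The counting part}
A sum $N'$ of independent Bernoulli variables with variance $v$ satisfies
\begin{equation}\label{eq:bern}
\tfrac12\log(2\pi ev)-o_{v\to\infty}(1)\le H(N')\le\tfrac12\log\bigl(2\pi e(v+\tfrac1{12})\bigr).
\end{equation}
The upper bound holds for every integer variable. The lower bound follows from the local limit theorem and the bound $\Pb(N'=j)\le Cv^{-1/2}$. Both are uniform, because $|\Ex e^{itN'}|\le e^{-2v\sin^2(t/2)}$.

\begin{lemma}\label{lem:count}
Let $S=\varnothing$, or let $S=E$ in the open case. Then $H(N\mid W\cup S)-H^0(N\mid W\cup S)\to0$.
\end{lemma}

\begin{proof}
Let $v=\Var(N\mid X_S)$, and let $v_0$ be its Gaussian analogue. Revealing $W$ changes $v$ by $O(m)$, by \S\ref{ss:cond}. It also changes $v_0$ by $O(m)$. Indeed, the Gaussian variance is the least energy of a function with values in $[0,1]$ that equals $\mathbf 1_A$ outside the revealed set, and changing such a function on $W$ changes its energy by $O(m)$.

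If $S=\varnothing$, then $v_0=\En(\mathbf 1_A)\to\infty$, and $v=v_0+O(1)$ by Lemma \ref{lem:sat}. The result follows from \eqref{eq:bern}.

Let $S=E$, with free bonds $U$. Let $b$ be the cut not touching $E$, and let $d\to\infty$ be its distance to $U^c$. On $U$ we have $\nabla\mathbf 1_A=\pm\delta_b$. Put $g=Q_U^{-1}\delta_b\ge0$. Then $v_0=g(b)=\pair{g,Qg}$, and $c\log d\le v_0\le C\log d$ by Lemma \ref{lem:cap}. The function $Qg$ equals $\delta_b$ on $U$, is nonpositive elsewhere, and has sum zero. Hence $\|Qg\|^2\le2$.

If $\nabla f=Qg$, then $N\mp\pair{f,\xi}$ is a function of $X_E$. Lemma \ref{lem:sat} gives $\Ex v\le v_0+C$. With \eqref{eq:bern} and Jensen's inequality, this proves the required upper bound.

For the lower bound, let $\Psi'$ be the normalized restriction of $\Psi$ given $X_E$. Put $w=\|T_g\Psi'\|^2$ and $\kappa'=\pair{\Psi',V_b\Psi'}=|K^E(b,b+1)|$. The operator $T_g$ does not change $X_E$, so $\Ex w=\|T_g\Psi\|^2\le v_0+C$. By \eqref{eq:heis} and Cauchy--Schwarz,
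$$vw\ge(v_0\kappa'/\kappa)^2.$$
The number $-\kappa'^2$ is the covariance of $\xi_b$ and $\xi_{b+1}$ given $X_E$. The block of $K$ between these two sites and $E$ has trace norm $O(d^{-1/2})$. So $\Ex|\kappa'^2-\kappa^2|=O(d^{-1/2})$ by Lemma \ref{lem:TV}, and the event $\Omega=\{\kappa'^2\ge(1-d^{-1/4})\kappa^2\}$ has probability $1-O(d^{-1/4})$. Jensen's inequality gives
$$\Ex[\mathbf 1_\Omega\log v]\ge\Pb(\Omega)\log\frac{(1-d^{-1/4})v_0^2\,\Pb(\Omega)}{v_0+C}=\log v_0-o(1).$$
Also $v\to\infty$ in probability, by Markov's inequality for $w$. Since entropy is nonnegative, \eqref{eq:bern} shows that the entropy of $N$ given any value of $X_{W\cup E}$ is at least $\frac12\log(2\pi ev)-\delta(v)$, for a bounded function $\delta$ that tends to zero at infinity. Integrating over $\Omega$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}\label{ss:comp}
Apply Proposition \ref{prop:sep} and Lemmas \ref{lem:loc} and \ref{lem:count} to \eqref{eq:decomp}. For each large $m$ we obtain
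$$\limsup|I(A;E)-I^0(A;E)-\nu c_m|\le C/\log m.$$
So $(c_m)$ is a Cauchy sequence, and its limit $c(\rho)$ has the required property. \qed

\part{Asymptotic formulas}\label{part:2}

\section{One interval}\label{s:one}

\subsection{Proof of Theorem \ref{thm:ring}}\label{ss:ring}
Combine the closed cases of Lemma \ref{lem:cauchy} and Theorem \ref{thm:comp}. \qed

\subsection{Proof of Theorem \ref{thm:line}}\label{ss:line}
Write $H_\ell$ and $H_{\ell,L}$ for the entropy of $\ell$ consecutive sites of $\Z$ and of $\Z_L$. For fixed $\ell$ we have $H_{\ell,L}\to H_\ell$. Let $h=\lim H_\ell/\ell$.

Apply the open cases of Lemma \ref{lem:cauchy} and Theorem \ref{thm:comp} with $\ell'=\ell$, letting $L$ grow sufficiently fast with $\ell$. We get $2H_\ell-H_{2\ell}=\frac18\log(\ell/2)+\beta+o(1)$ for a constant $\beta=\beta(\rho)$. Thus $e(\ell)=H_\ell-h\ell-\frac18\log\ell$ satisfies $2e(\ell)-e(2\ell)\to\beta$. Since $e(\ell)=o(\ell)$, we have
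$$e(\ell)=\sum_{j\ge0}2^{-j-1}\bigl(2e(2^j\ell)-e(2^{j+1}\ell)\bigr)\longrightarrow\beta.$$

It remains to compute $h$. By stationarity, $H_{\ell,L}$ is concave in $\ell$, so $H_{\ell,L}\ge\frac\ell LH_{L,L}$. Applying this to $\ell$ and to $L-\ell$, we get
$$0\le H_{\ell,L}-\tfrac\ell LH_{L,L}\le H_{\ell,L}+H_{L-\ell,L}-H_{L,L}.$$
By Theorem \ref{thm:ring}, the right-hand side is $O(\log\ell)$ for large $\ell\le L/2$. Hence $h=\lim H_{L,L}/L$.

The logarithm of \eqref{eq:gas} is a sum over pairs, so its mean involves only the two-point function $(n/L)^2-|K(x,y)|^2$. We have $\sum_{j\ne0}\log|1-\zeta^j|=\log L$ and $\sum_{j\ne0}|K(0,j)|^2=\frac nL(1-\frac nL)$. It follows that
$$\frac{H_{L,L}}L=\sum_{j=1}^{L-1}|K(0,j)|^2\log(L|1-\zeta^j|)\longrightarrow\frac2{\pi^2}\sum_{j\ge1}\frac{\sin^2(\pi\rho j)}{j^2}\log(2\pi j),$$
by dominated convergence. The stated integral is obtained by integrating Kummer's series
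$$\log\frac{\Gamma(t)}{\Gamma(1-t)}=\frac2\pi\sum_{j\ge1}\frac{\gamma_{\mathrm E}+\log(2\pi j)}j\sin(2\pi jt)$$
over $[0,\rho]$. For $\rho=1/2$ only odd $j$ contribute, and the stated value follows from $\sum_{j\ge1}j^{-2}\log j=\frac{\pi^2}6(12\log\mathrm A-\gamma_{\mathrm E}-\log2\pi)$. \qed

\section{Several intervals}\label{s:several}

We return to the setting of \S\ref{ss:introseveral}. Constants may now depend on the intervals. Put $A=\bigcup_iA_i$, let $B_i$ be the gap following $A_i$, and put
$$N=(N_{B_1},\ldots,N_{B_{k-1}}),\qquad \mathcal T=\sum_iH(A_i)-H(A).$$
A function $f$ with compact support in $(0,\lambda)$ is identified with the function $f(x/\ell)$ on $\Z_L$. If $f$ is smooth, then $\En(f)\to\En_\lambda(f)$ by \eqref{eq:Lambda} and Riemann sums.

\subsection{The continuum limit on the Gaussian side}

\begin{lemma}\label{lem:cont}
We have $H^0(N\mid A)\to\frac12\log\det(2\pi e\Sigma)$ and $\limsup\mathcal T^0\le\CG$.
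\end{lemma}

\begin{proof}
Every site of $A$ is within distance $C\ell$ of at least $c\ell$ sites outside $A$. Hence $\Lambda_A\ge c/\ell$.

Let $J$ be one of the $J_i$ or their union. Let $\varphi$ be smooth with compact support, and let $p$ be continuous. We claim that
\begin{equation}\label{eq:gamma}
\min_{\operatorname{supp}f\subseteq\ell J}\bigl(\En(\varphi+f)-2\ell^{-1}\pair{p,f}\bigr)\longrightarrow\inf_{f\in C_c^\infty(J^\circ)}\Bigl(\En_\lambda(\varphi+f)-2\int pf\Bigr).
\end{equation}
Smooth test functions give the upper bound. For the lower bound, view the minimizers as step functions of $x/\ell$. They are bounded in $L^2$, since $\Lambda_A\ge c/\ell$. Let $f$ be a weak limit. Discard from $\En$ the pairs at distance less than $\epsilon\ell$, use convexity, and let $\epsilon\to0$. This shows that the continuum functional at $f$ is at most the lower limit of the minima. In particular $f\in H^{1/2}$, with support in $J$. Shrinking and mollifying on each interval approximates $f$ in $H^{1/2}$ by elements of $C_c^\infty(J^\circ)$. This proves \eqref{eq:gamma}.

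Taking $p=0$ and $J=\bigcup_iJ_i$ shows that the Gaussian covariance of $N$ given $A$ tends to $\Sigma$. This is the first assertion.

Next take $\varphi=0$ and $J=J_i$. The minimizer is $f_{i,p}=\ell^{-1}\Lambda_{A_i}^{-1}p$, and the functional at $f$ exceeds its minimum by $\En(f-f_{i,p})$. So $f_{i,p}$ is asymptotically close in energy to every smooth near-minimizer of the continuum problem. Let $p$ run over the monomials of degree at most $r$. Then the Gram matrices of the $f_{i,p}$ converge to those of linearly independent elements in the closures of the spaces $C_c^\infty(J_i^\circ)$. Let $\mathcal T_r^0$ be the expression in the definition of $\CG$, formed with $\En$ and the families $(f_{i,p})_p$. It follows that $\lim\mathcal T_r^0\le\CG$.

It remains to compare $\mathcal T_r^0$ with $\mathcal T^0$. Put $M=\bigoplus_i\Lambda_{A_i}\ge c/\ell$ and $\Xi=M^{-1/2}(\Lambda_A-M)M^{-1/2}$. Let $P$ be the orthogonal projection onto the span of the vectors $M^{-1/2}(p\mathbf 1_{A_i})$. Then
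$$\mathcal T^0=-\tfrac12\log\det(1+\Xi),\qquad \mathcal T_r^0=-\tfrac12\log\det(1+P\Xi P).$$
The kernel $\ell^2(\Lambda_A-M)$ converges uniformly to a continuous function on each $J_i\times J_j$. So $\|\Xi\|_\HS\le C$, and $M\le\Lambda_A+C/\ell\le C'\Lambda_A$ gives $1+\Xi\ge c$. Polynomial approximation gives $\limsup\|\Xi-P\Xi P\|_\HS\to0$ as $r\to\infty$. Both $\Xi$ and $P\Xi P$ have zero diagonal blocks, hence zero trace. Differentiating $\tr(\Xi-\log(1+\Xi))$ along the segment between them, we obtain $|\mathcal T^0-\mathcal T_r^0|\le C\|\Xi-P\Xi P\|_\HS$. Now let $r\to\infty$.
\end{proof}

\subsection{Reduction to the numbers of points in the gaps}

\begin{lemma}\label{lem:reduce}
We have $\mathcal T-\mathcal T^0=H(N\mid A)-H^0(N\mid A)+o(1)$.
\end{lemma}

\begin{proof}
Put $S_j=A\cup B_1\cup\cdots\cup B_{j-1}$. Reveal $X_A$, then $N$, and then the gaps one at a time. On both sides the chain rule gives
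$$H(\Z_L)=H(A)+H(N\mid A)+\sum_{j=1}^k\bigl(H(\Z_L)-H(B_j^c)\bigr)+\sum_{j=1}^{k-1}I(B_j;B_{j+1}\cup\cdots\cup B_k\mid\CF_{S_j}).$$
Apply Proposition \ref{prop:sep} with cuts in the middle of $A_j$ and $A_{j+1}$, and $m\ge c\ell$. It shows that the last sum is the same on the two sides up to $o(1)$.

Write $\delta=H-H^0$. Theorem \ref{thm:comp} gives $\delta(\Z_L)-\delta(B_j^c)=\delta(B_j)-2c(\rho)+o(1)$. Joining the $2k$ arcs one after another, it also gives
$$\sum_i\delta(A_i)+\sum_j\delta(B_j)-\delta(\Z_L)=2k\,c(\rho)+o(1).$$
The constants cancel, and we are left with $\sum_i\delta(A_i)-\delta(A)=\delta(N\mid A)+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:main}
For a positive definite matrix $\Sigma'$, let $q_{\Sigma'}$ be the centered Gaussian density with covariance $\Sigma'$. By Poisson summation, its periodization is $\Theta_{\Sigma'}$.

\emph{Upper bound.} For $j<k$ choose a smooth $\varphi_j$ equal to $1$ near $J_j'$ and to $0$ near the other gaps. Let $\Sigma'$ be the Gram matrix of these functions, and put $\mathbf e=(\pair{\varphi_j,\xi})_j$. Then $N-\mathbf e$ is a function of $X_A$. Given $X_A$, the vector $\mathbf e$ therefore lies in a known coset of $\Z^{k-1}$. On that coset $q_{\Sigma'}/\Theta_{\Sigma'}$ is a probability distribution. Gibbs' inequality gives
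$$H(N\mid A)\le\Ex\bigl[-\log q_{\Sigma'}(\mathbf e)+\log\Theta_{\Sigma'}(\mathbf e)\bigr].$$
By Lemmas \ref{lem:sat} and \ref{lem:clt} (i), the vector $\mathbf e$ converges in law and in second moments to $q_{\Sigma'}$. So the right-hand side tends to $\frac12\log\det(2\pi e\Sigma')+D(\Sigma')$. We may take $\Sigma'$ arbitrarily close to $\Sigma$. Lemmas \ref{lem:cont} and \ref{lem:reduce} now give $\limsup\mathcal T\le\CG+D(\Sigma)$.

\emph{Lower bound.} On each $J_i$ choose a smooth $\psi_i$ equal to $0$ near the left end and to $1$ near the right end. Take $\varphi_j$ equal to $\psi_j$ on $J_j$, to $1$ on $J_j'$, to $1-\psi_{j+1}$ on $J_{j+1}$, and to $0$ elsewhere. The sum of $\xi$ over any fixed set is deterministic modulo $1$. So there are constants $a_i$ such that the phases
$$\vartheta_i:=\pair{\psi_i\mathbf 1_{A_i},\xi}+a_i\in\R/\Z$$
satisfy $\vartheta_j-\vartheta_{j+1}\equiv\mathbf e_j\pmod 1$. Choose families $\mathbf f_i$ as in \S\ref{ss:introseveral}, and put $\sigma_i=\pair{\mathbf f_i,\xi}$. The pair $(\sigma_i,\vartheta_i)$ is a function of $X_{A_i}$.

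Consider the joint characteristic function of these pairs, with integer frequencies $p_i$ for the phases. If $\sum_ip_i=0$, it is a value of the characteristic function of $(\sigma,\mathbf e)$, and Lemma \ref{lem:clt} (i) applies. Otherwise Lemma \ref{lem:clt} (ii) applies, with $\sum_b\alpha_b=2\pi\sum_ip_i$, and it tends to zero. Hence the pairs have a limit law, in which $(\sigma,\mathbf e)$ is Gaussian with covariance given by $\En_\lambda$, and $\vartheta_k$ is uniform and independent of $(\sigma,\mathbf e)$.

The number $\mathcal T$ is the relative entropy of a joint law with respect to the product of its marginals. This quantity cannot increase when we pass to functions of the $X_{A_i}$, and it is lower semicontinuous under convergence in law. In the limit, each $\vartheta_i$ is uniform and independent of $\sigma_i$. Given $\sigma$, the phases have joint differential entropy $-D(\Sigma'')$, where $\Sigma''$ is the conditional covariance of $\mathbf e$. Therefore
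$$\liminf\mathcal T\ge\frac12\log\frac{\prod_i\det\operatorname{Gram}(\mathbf f_i)}{\det\operatorname{Gram}(\mathbf f_1,\ldots,\mathbf f_k)}+D(\Sigma'').$$
As the spans of the $\mathbf f_i$ increase to dense subspaces, the first term increases to $\CG$ and $\Sigma''\to\Sigma$. This proves the theorem on the ring. The statement on $\Z$ follows by letting $L$ grow sufficiently fast with $\ell$. \qed

\subsection{Proof of Corollary \ref{cor:two}}\label{ss:two}
By Douglas's formula, $2\pi\En_\lambda(f)$ is the Dirichlet integral of the harmonic extension of $f$ to the disc. A M\"obius map sends the four endpoints to $0,\eta,1,\infty$. A multiple of $\int dz/\sqrt{z(\eta-z)(1-z)}$ then maps the domain onto the rectangle $[0,\pi]\times[0,\tau]$, and the two intervals become its horizontal sides.

The functions $\sin(ju)$, $j\ge1$, on a horizontal side form an orthogonal basis for the closure of $C_c^\infty(J_i^\circ)$. Different values of $j$ do not interact. For a given $j$, the Gram matrix of the two sides is proportional to
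$$\begin{pmatrix}\cosh j\tau&-1\\-1&\cosh j\tau\end{pmatrix}.$$
So $\CG=-\frac12\sum_j\log(1-\cosh^{-2}j\tau)=\sum_j\log\coth j\tau$. The function of least energy with values $0$ and $1$ on the vertical sides is linear, and its Dirichlet integral is $\tau/\pi$. Hence $2\pi^2\Sigma=\tau$, and $\Theta_\Sigma=\Theta$. \qed

\end{document}
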